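\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
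\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Brownian motion of droplets]{The sharp interface limit for the\\
Cahn-Hilliard-Cook equation:\\ Brownian motion of droplets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Cahn-Hilliard equation on the torus with thermal noise, that is,
the divergence of space-time white noise, at temperature $T$ and with interface
width $\eps\to0$. We prove that a droplet started near equilibrium keeps its shape
up to times $\exp(o(1/T))$, and that its center performs a Brownian motion with
diffusion constant $dT/(1-m^2)$. Here $d$ is the dimension and $m$ is the conserved
mass. For the renormalized equation in dimension two this holds for every noise
strength $\eps^\sigma$ with $\sigma>1/2$. With an ultraviolet cutoff it holds in
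every dimension $d\ge2$, and the ratio $T/\eps^{d-1}$ may tend to zero arbitrarily
slowly. The proof uses no spectral estimate for the linearized operator. It combines
time reversal with a large deviation principle for the Gibbs measure, which we prove
in the same range of temperatures.
\end{abstract}

\maketitle

\section{Introduction}

We study the motion of sharp interfaces on long time scales for the
Cahn-Hilliard-Cook equation
\begin{equation}\label{main}
\partial_t u=\Delta\big(-\eps\Delta u+\eps^{-1}f'(u)\big)+\sqrt{2T}\,\dv\xi
\end{equation}
on the unit torus $\cD=\R^d/\mathbb Z^d$, $d\ge2$. The unknown $u$ is the
concentration in a binary mixture, $f(u)=\frac14(u^2-1)^2$, and $\eps$ is the width
of the layers between the phases $u=\pm1$. The forcing $\xi$ is an $\R^d$-valued
space-time white noise and $T=T_\eps$ is the temperature. For comparison with the
literature we also write the noise strength as $\sqrt{2T}=\eps^\sigma$.

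This is the equation of Cook \cite{cook}, or Model B of \cite{hh}. Its noise is
dictated by the fluctuation-dissipation relation: the mass $m=\int u$ is conserved,
and the Gibbs measure is reversible. Solutions are distributions, so the nonlinearity
needs a renormalization or a cutoff. A droplet of diameter $\eps$ has energy of order
$\eps^{d-1}$. The relevant small parameter is therefore
\[
\tau:=T\eps^{1-d},
\]
and limiting values $\pm1$ can be expected only if $\tau\to0$. In terms of powers of
$\eps$, this means $\sigma>(d-1)/2$.

\subsection{Phase transitions and noise}

Without noise, solutions converge to the Hele-Shaw (Mullins-Sekerka) flow as long as
that flow is smooth \cite{abc}. Antonopoulou, Bl\"omker and Karali \cite{abk} showed
that this limit persists under an $H^{-1}$-valued Wiener process of strength
$\eps^\sigma$, with $\sigma>23/3$ for $d=2$ and $\sigma>11$ for $d=3$. They asked for
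a description of the random motion of the interface. They also pointed out that the
available spectral estimates confine their method to very small noise and to times of
order one.

For large $\sigma$, their result was extended to space-time white noise and to the
noise in \eqref{main} in \cite{byz,bm}. For spatially regular noise and
$\sigma>1/2$, Yang and Zhu \cite{yz} obtained varifold solutions in the limit. All
these limits are deterministic. A random limit was derived in \cite{yz} for noise that
is smoothed in time, and was observed numerically in \cite{abnp}. For the Allen-Cahn
equation with noise smoothed in time, see \cite{xz} and the references there.

On longer time scales, the motion of fronts in dimension one is treated in
\cite{abk1,bbb}. In higher dimensions the results closest to ours are
\cite{abbk,bs}. They derive a stochastic equation for the center of a droplet, for
the mass conserving Allen-Cahn equation and for the Cahn-Hilliard equation
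respectively. They rest on the spectral theory of the droplet manifold and need
spatially smooth noise whose strength is a high power of $\eps$. For thermal noise,
the random motion of interfaces and droplets was described at the physical level of
rigor by Kawasaki and Ohta \cite{ko}.

\subsection{Main Results}

We prove that, in the sharp interface limit of \eqref{main}, a spherical droplet
moves on the time scale $1/T$ as a Brownian motion with diffusion constant
\begin{equation}\label{D}
D=\frac{d\,T}{1-m^2}
\end{equation}
(Theorem \ref{thm:main}). The description remains valid up to times $\exp(o(1/T))$.
In a weak external field the droplet obeys a Langevin equation with the Einstein
relation (Corollary \ref{cor:einstein}). To our knowledge this is the first derivation
of a random limiting motion from \eqref{main} in dimension $d\ge2$.

For the renormalized equation in dimension two we need only $\tau\log(1/\eps)\to0$,
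which covers all $\sigma>1/2$. For the equation with a cutoff, in any dimension, no
relation between $\tau$ and $\eps$ is needed. The result then gives the diffusion
constant, up to a small relative error, even at the critical strength
$\sigma=(d-1)/2$ (Remark \ref{rem:critical}). The initial law has to be close to
equilibrium in the sense of relative entropy; see Remark \ref{rem:scope} for what is
not covered.

The main estimate is a large deviation principle for the Gibbs measure, with the
perimeter as rate function (Theorem \ref{thm:ldp}). Its proof follows the scheme known
for Kac models \cite{bbbp,biv}, which joins a Peierls argument to the bound of Modica
\cite{modica}. We carry this out inside the variational formula that Barashkov and
Gubinelli \cite{bg} introduced to the study of $\Phi^4$ measures. Surface order
bounds for such measures, without the sharp constant, are proved in \cite{cgw}. The
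dynamical part uses the forward and backward martingales of Lyons and Zheng \cite{lz}
and an inequality of Kipnis and Varadhan \cite{kv}. The observation that replaces the
spectral estimate is that the gradient of the center of the droplet is close to a
vector field that preserves the Gibbs measure exactly.

\subsection{Outline of the paper}

Section \ref{sec:formal} derives \eqref{D} formally. Section \ref{sec:main} fixes the
setting and states the results, and Section \ref{sec:proof} proves them.

\section{Formal asymptotics}\label{sec:formal}

Apart from the notation and the identity \eqref{gamma}, this section is heuristic and
is not used later.

Let $\HH$ be the space of elements of $H^{-1}(\cD)$ with mean zero, with scalar product
$\langle g,g'\rangle=\int g\,(-\Delta)^{-1}g'$. The time integral $\cW$ of $\dv\xi$ is
a cylindrical Wiener process on $\HH$. We write
$c_f=\int_{-1}^1\sqrt{2f}=2\sqrt2/3$ for the surface tension.

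\subsection{The Hele-Shaw problem with thermal noise}

Let $v=-\eps\Delta u+\eps^{-1}f'(u)$. The outer expansion gives $u\approx\chi(t)$,
where $\chi(t)=\pm1$ on the two sides of an interface $\Gamma(t)$. The solvability
condition of the inner expansion ties $v$ to the mean curvature $H$. This leads to the
stochastic Hele-Shaw problem (cf.\ \cite{ko})
\begin{equation}\label{HS}
d\chi=\Delta v\,dt+\sqrt{2T}\,d\cW\quad\text{in }\cD,\qquad
v=\tfrac12c_fH\quad\text{on }\Gamma(t).
\end{equation}
For small $T$, surface tension keeps a droplet close to a ball, but it does not resist
translations.

\subsection{The motion of the center}

Fix $R_0\in(0,\frac12)$. From now on, $\chi$ equals $1$ on the ball of radius $R_0$
around the origin and $-1$ elsewhere. We set $m=\int\chi$ and
$\chi_x=\chi(\cdot-x)$. By Parseval's identity,
$\sum_i\|\partial_i\chi\|_\HH^2=\|\chi-m\|_{L^2}^2=1-m^2$. The symmetries of the cube
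then give
\begin{equation}\label{gamma}
\langle\partial_i\chi_x,\partial_j\chi_x\rangle=\gamma\,\delta_{ij},\qquad
\gamma:=\frac{1-m^2}{d}.
\end{equation}

Insert $\chi(t)\approx\chi_{X(t)}$ in \eqref{HS} and take the scalar product with
$\partial_i\chi_X$. The term with $v$ is a multiple of $\int_\Gamma Hn_i$, which
vanishes. Hence $dX=\sqrt{2T/\gamma}\,d\beta$, where
\begin{equation}\label{beta}
\beta_i(t):=-\gamma^{-1/2}\int_0^t\langle\partial_i\chi_{X(s)},d\cW(s)\rangle .
\end{equation}
By \eqref{gamma} and L\'evy's theorem, $\beta$ is a standard Brownian motion in $\R^d$.
This is \eqref{D}. For small droplets, $D$ is proportional to $TR_0^{-d}$.

\begin{remark}
This computation neglects the fluctuations of the shape and of the bulk. On the time
scale $1/T$, any error of order $T$ in the velocity would change the result. For
$\sigma$ close to $(d-1)/2$, the quadratic terms in the chemical potential have size
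$\tau/\eps$ and are not even small.
\end{remark}

\section{The sharp interface limit}\label{sec:main}

Fix a smooth radial function $\varrho:\R^d\to[0,1]$ that is supported in the unit ball
and equals $1$ near the origin. For large $\Lambda$ we use the following objects.
\begin{itemize}
\item $\sS$ is the Fourier multiplier with symbol $\varrho(\eps k/\Lambda)$,
$k\in2\pi\mathbb Z^d$, and $\sP$ is the projection onto the modes
$|k|\le K:=\Lambda/\eps$.
\item $f_\Lambda$ is the $C^2$ function that equals $f$ for $|r|\le\Lambda^{1/4}$ and
has a constant second derivative outside this interval.
\item $\mu$ is the centered Gaussian measure with covariance
$T(\eps^{-1}-\eps\Delta)^{-1}$, and $\mu_m$ is $\mu$ conditioned on $\int u=m$.
\item $\mathfrak c$ is the variance of $\sS u(x)$ under $\mu$, and
$U(r):=f_\Lambda(r)-\frac12(1+3\mathfrak c)r^2$.
\end{itemize}
The equation with cutoff $\Lambda$ and its Gibbs measure are
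\begin{gather}
du=\Delta\big(-\eps\Delta u+\eps^{-1}u+\eps^{-1}\sS\,U'(\sS u)\big)dt+\sqrt{2T}\,d\cW,
\label{CH}\\
\nu(du)\propto\exp\Big(-\frac1{\eps T}\int_\cD U(\sS u)\Big)\mu_m(du).\label{gibbs}
\end{gather}
The cutoff acts only on wavelengths far below $\eps$ and on amplitudes far above $1$.
For $d=2$, the limit $\Lambda\to\infty$ gives the renormalized equation, which is
\eqref{main} with $f'(u)$ replaced by $:\!u^3\!:-u$. Then $\nu$ is the $\Phi^4_2$
measure with prescribed mass. Put $\mathsf v(\Lambda)=\log\Lambda$ for $d=2$ and
$\mathsf v(\Lambda)=\Lambda^{d-2}$ for $d\ge3$, so that
$\mathfrak c\le C\tau\mathsf v(\Lambda)$.

\begin{assumption}\label{ass:T}
As $\eps\to0$, one of the following holds.
\begin{enumerate}
\item[(A)] $d\ge2$, the equation is \eqref{CH}, and
$\varkappa:=\tau\mathsf v(\Lambda)+\Lambda^{-1}\to0$.
\item[(B)] $d=2$, the equation is the renormalized one, and $\tau\log(1/\eps)\to0$.
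In this case $\sP$ is defined with $\Lambda=T^{-100}$.
\end{enumerate}
\end{assumption}

A cylinder function is a function of finitely many Fourier modes that is smooth and
has bounded derivatives of all orders. Its gradient in $\HH$ is denoted by $\nabla F$.
The following result is known \cite{ar}.

\begin{theorem}\label{thm:exist}
The form $T\int\|\nabla F\|_\HH^2\,d\nu$ on cylinder functions is closable. Its closure
is associated with a $\nu$-reversible diffusion, and this diffusion is a weak solution
of the equation.
\end{theorem}

By the solution we always mean this process. In case (A) it is the only solution,
since the modes $|k|\le K$ solve a finite system with Lipschitz drift and the others are
Ornstein-Uhlenbeck processes. For the pathwise theory in case (B), and its relation to
this process, see \cite{ryz}.

\subsection{Statement of the Main Theorem}

For $g\in BV(\cD;\{\pm1\})$ let $\Per(g)=\frac12\int|\nabla g|$, and let $\Per=\infty$
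on the rest of $L^2(\cD)$. The ball is an isolated local minimizer of the perimeter
\cite[Theorem 1.1]{afm}. That is, there is $\eta_0>0$ such that every $g$ with mean $m$
and $\min_x\|g-\chi_x\|_{L^2}\le\eta_0$ is either a translate of $\chi$ or satisfies
$\Per(g)>\Per(\chi)$. We define
\[
\sd(u):=\min_x\|\sP u-\chi_x\|_{L^2},\qquad \cN:=\{\sd\le\eta_0\},\qquad
\nu^\circ:=\nu(\,\cdot\,|\,\cN).
\]
Thus $\nu^\circ$ is the equilibrium state of a droplet. We write
$\cH(\cdot|\cdot)$ for the relative entropy.

\begin{assumption}\label{ass:IC}
The law $\nu_0$ of $u(0)$ satisfies $T\cH_0\to0$, where $\cH_0:=\cH(\nu_0|\nu^\circ)$.
\end{assumption}

This says that the excess free energy of the initial state tends to zero. The center
of $u$ is defined by
\[
X_i(u):=\frac1{2\pi}\arg\int_\cD u(x)e^{2\pi\mathrm ix_i}\,dx .
\]
Since $\int\chi\cos(2\pi x_i)\,dx>0$, we have $X(\chi_x)=x$. Let $X(t)\in\R^d$ be a
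continuous lift of $X(u(t))$, stopped if one of these integrals vanishes. Let $\beta$
be the Brownian motion \eqref{beta}.

\begin{theorem}\label{thm:main}{\rm\textbf{(Main Theorem)}}
Let Assumptions \ref{ass:T} and \ref{ass:IC} hold. Let $\lambda=\lambda_\eps\ge1$ and
$N=N_\eps\in\mathbb N$ satisfy $T\log(\lambda N)\to0$, and put $t_j=j\lambda/T$.
\begin{enumerate}
\item[(i)] The droplet keeps its shape:
\[
\sup_{0\le t\le t_N}\|\sP u(t)-\chi_{X(t)}\|_{L^2}\longrightarrow0
\quad\text{in probability.}
\]
\item[(ii)] Suppose that $\cH_0$ is bounded. For every choice of $j=j_\eps<N$, and with
$D$ from \eqref{D},
\begin{equation}\label{conv}
\lambda^{-1/2}\sup_{t_j\le t\le t_{j+1}}
\big|X(t)-X(t_j)-\sqrt{2D}\,\big(\beta(t)-\beta(t_j)\big)\big|\longrightarrow0
\end{equation}
in probability. In particular, $X(\cdot/T)-X(0)$ converges in law to
$\sqrt{2d/(1-m^2)}$ times a standard Brownian motion.
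\item[(iii)] In general, \eqref{conv} holds for every choice of $j_\eps<N$ outside a
deterministic set of at most $C(1+\cH_0)$ indices.
\end{enumerate}
\end{theorem}

\begin{cor}\label{cor:einstein}
Let $\cH_0$ be bounded, let $\Psi$ be smooth, and add the term $T\Delta\Psi\,dt$ to the
equation. Put $\mathcal U(x)=\int\Psi\chi_x$. Then
$\sup_{t\le1}|X(t/T)-Y(t)|\to0$ in probability, where $Y(0)=X(0)$ and, for a standard
Brownian motion $\tilde\beta$,
\[
dY=-\gamma^{-1}\nabla\mathcal U(Y)\,dt+\sqrt{2/\gamma}\,d\tilde\beta .
\]
\end{cor}

The information on the Gibbs measure that we need is the following.

\begin{theorem}\label{thm:ldp}
Under Assumption \ref{ass:T}, the law of $\sP u$ under $\nu$ satisfies a large deviation
principle in $\{g\in L^2(\cD):\int g=m\}$ with speed $1/T$ and good rate function
$c_f(\Per-\min\Per)$. The minimum is taken over the same space.
\end{theorem}

\begin{remark}\label{rem:critical}
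Assumption (A) does not couple $\eps$ to $\tau$ and $\Lambda$. Take $\nu_0=\nu^\circ$ and
$\lambda=N=1$. Then for every $\delta>0$ there is $\delta'>0$ such that the left-hand side
of \eqref{conv} is at most $\delta$ with probability at least $1-\delta$, whenever
$\eps+\varkappa\le\delta'$. This applies to a fixed $\Lambda$ and a fixed small $\tau>0$,
uniformly in $\eps$. In microscopic units, a droplet in a box of side $L=1/\eps$ at a fixed
low temperature diffuses on the time scale $L^{d+2}$.
\end{remark}

\begin{remark}\label{rem:scope}
By translation invariance, (i) and (ii) also hold for $\nu^\circ$ conditioned on a given
value of the center. We do not treat deterministic initial data, interfaces far from
equilibrium, or the fluctuations of the shape in \eqref{HS}. The torus is essential for our
argument. At a fixed $\tau>0$ we expect an exact limit in which $1-m^2$ is replaced by
$m_*^2-m^2$, with $m_*$ the spontaneous magnetization. We do not prove this.
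\end{remark}

\section{The proof of the Main Theorem}\label{sec:proof}

\subsection{Idea of Proof}

The proof has four steps.
\begin{enumerate}
\item We write probabilities under the Gibbs measure as costs of a control problem. We then
modify a control near a given interface, so as to remove or to create that interface. All
errors are proportional to the size of the interface and not to the volume.
\item A Peierls argument turns this into Theorem \ref{thm:ldp}. It follows that the solution
stays close to the translates of $\chi$.
\item Translating the modes $|k|\le K$ preserves $\nu$. Near the translates of $\chi$, the
generator of this motion is close to the gradient of a suitably defined center.
\item By time reversal, the drift of the center is then the sum of a small forward martingale
and a small backward martingale.
\end{enumerate}
We often use the entropy inequality: for probability measures $P,Q$ and an event $E$,
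\begin{equation}\label{entropy}
P(E)\log\big(1/Q(E)\big)\le\cH(P|Q)+\log2 .
\end{equation}

\subsection{A variational formula}

Until the end of Section \ref{sec:mass} we consider case (A), and we write $f$ for
$f_\Lambda$. We use the microscopic field $\phi(y)=u(\eps y)$ on the torus of side
$L=1/\eps$. Integrals are over this torus, a bar denotes the spatial mean, and
\[
\varphi:=\sS\phi,\qquad V(\phi):=\int U(\varphi).
\]
In these variables $\sS$ has the symbol $\varrho(k/\Lambda)$, the measure $\mu$ has the
covariance $\tau(1-\Delta)^{-1}$, and $1/T=L^{d-1}/\tau$. Let
$\nu_*\propto e^{-V/\tau}\mu$ be the Gibbs measure without the mass constraint.

Uniformly in $\Lambda$ we have $f(r)\ge\frac14(|r|-1)^2$ and
\begin{equation}\label{f1}
-1\le f''\le3\Lambda^{1/2},\quad |f'|\le C(1+f)^{3/4},\quad
f(r)\ge c\,r^2\min\{r^2,\Lambda^{1/2}\}-C .
\end{equation}
In particular $(1+f)^{1/4}$ is uniformly Lipschitz, so that
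\begin{equation}\label{f2}
|U(r+r')-U(r)|\le C\big((1+f(r))^{3/4}+|r'|^3\big)|r'| .
\end{equation}
We have $U\ge\frac12f-C$. By Jensen's inequality, the normalizing constants of $\nu_*$ and
$\nu$ are at least $e^{-CL^d/\tau}$. Hence, for every sufficiently large $C_0$,
\begin{equation}\label{G}
\nu_*(G^c)+\nu(G^c)\le e^{-L/T},\qquad G:=\Big\{\int f(\varphi)\le C_0L^d\Big\}.
\end{equation}

\begin{definition}
A \emph{control} is a pair $(W,\dot\psi)$ on some filtered probability space. Here $W$ is a
cylindrical Wiener process on $L^2$, and $\dot\psi$ is a progressively measurable, square
integrable process in $H^1$, both indexed by $[0,1]$. We set
\begin{gather*}
\psi=\int_0^1\dot\psi\,dt,\qquad Z=\sqrt\tau\,(1-\Delta)^{-1/2}W_1,\qquad \phi=\psi+Z,\\
\cJ=\EE\Big[\frac12\int_0^1\|\dot\psi\|_{H^1}^2\,dt+V(\phi)\Big]
+\tau\log\int e^{-V/\tau}d\mu .
\end{gather*}
\end{definition}

The next statement is F\"ollmer's representation of the entropy relative to a Gaussian
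measure (see \cite{lehec}), combined with the Gibbs variational identity.

\begin{theorem}\label{thm:follmer}
Every control satisfies $\cJ\ge\tau\,\cH(\mathrm{Law}(\phi)\,|\,\nu_*)\ge0$. For every event
$E$ with $\nu_*(E)>0$ there is a control with
$\mathrm{Law}(\phi)=\nu_*(\cdot|E)$ and $\cJ=-\tau\log\nu_*(E)$.
\end{theorem}

\subsection{Technical Lemmas}

Let $S$ be a nonempty closed set, and put
\[
\omega:=\Big(1+\frac{\dist(\cdot,S)}{4d}\Big)^{-2d}.
\]
Then $|\nabla\omega|\le\omega/2$ and $\omega(x)\le C(1+|x-y|)^{2d}\omega(y)$. Moreover,
$\int\omega$ is bounded by a constant times the number of unit cubes needed to cover $S$.

A \emph{sign function} is a $\{\pm1\}$-valued function that is locally constant outside $S$.
Let $s$ be a sign function, and let $a,b$ be Lipschitz functions with
\begin{equation}\label{ab}
|a|\le1,\qquad |a-s|+|b|+|\nabla a|+|\nabla b|\le C\omega .
\end{equation}
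All these objects are deterministic. From a given control we obtain a new one by
\[
W'=sW,\qquad \dot\psi'=a\dot\psi+b .
\]
Primes refer to the new control. We also set
\[
\hat\varphi:=a\varphi+b,\qquad
e:=1+f(\varphi)+\int_0^1\big(|\nabla\dot\psi|^2+\dot\psi^2\big)dt .
\]

\begin{lemma}\label{lem:err}
With a constant that depends only on the one in \eqref{ab},
\begin{align}
\EE\int\big(\omega|\varphi-\psi|^2+\omega^{-1}|\varphi'-\hat\varphi|^2\big)
&\le C\varkappa\,\EE\int\omega e,\label{err1}\\
\EE\int|U(\varphi')-U(\hat\varphi)|&\le C\varkappa^{1/2}\,\EE\int\omega e.\label{err2}
\end{align}
\end{lemma}

\begin{proof}
The kernel of $\sS$ has integral one and decays rapidly on the scale $1/\Lambda$. Hence
$\int\omega|(\sS-1)\psi|^2\le C\Lambda^{-2}\int\omega|\nabla\psi|^2$. Together with
$\EE(\sS Z)^2=\mathfrak c$, this bounds the first term in \eqref{err1}.

Write $\varphi'-\hat\varphi=r_1+r_2$, where
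\[
r_1=\sS(a\psi)-a\,\sS\psi+\sS b-b,\qquad r_2=\sS Z'-a\,\sS Z .
\]
By \eqref{ab}, the increments of $a$ and $b$ between $x$ and $y$ are at most
$C|x-y|(1+|x-y|)^{2d}\omega(x)$. Thus
\begin{equation}\label{r1}
\int\omega^{-1}r_1^2\le C\Lambda^{-2}\int\omega(1+\psi^2).
\end{equation}
Let $\mathsf G$ be the kernel of $\sS(1-\Delta)^{-1/2}$. It satisfies
$\tau\int\mathsf G^2=\mathfrak c$, and it decays rapidly for $|z|\ge1$, uniformly in
$\Lambda$. The variable $r_2(x)$ is a centered Gaussian with variance
$\tau\int\mathsf G(x-y)^2(s(y)-a(x))^2dy$. For $|x-y|<\dist(x,S)$ we have $s(y)=s(x)$, so
$|s(y)-a(x)|\le C\omega(x)$. The variance is therefore at most $C\varkappa\,\omega(x)^2$.
This completes \eqref{err1}.

Since $|U''|\le C\Lambda^{1/2}$, we have
\[
|U(\varphi')-U(\hat\varphi+r_2)|\le C\Lambda^{1/2}(1+|\hat\varphi|+|r_1|+|r_2|)\,|r_1| .
\]
By \eqref{r1} and the Cauchy-Schwarz inequality, this contributes at most
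$C\Lambda^{-1/2}\EE\int\omega e$. Finally, \eqref{f2} gives
$|U(\hat\varphi+r_2)-U(\hat\varphi)|\le C(e^{3/4}+|r_2|^3)|r_2|$. H\"older's inequality and
$\EE(r_2/\omega)^4\le C\varkappa^2$ yield \eqref{err2}.
\end{proof}

For $0<w\le1$, convexity gives the pointwise inequality
\begin{equation}\label{ims}
|\nabla((1-w)g)|^2\le(1-w)|\nabla g|^2+w^{-1}|\nabla w|^2g^2 .
\end{equation}
Our first modification flips signs at a cost that is bounded, but not sharp.

\begin{lemma}\label{lem:crude}
For $a=(1-\omega)s$, $b=0$ and small $\eps$,
\[
\cJ'\le\cJ-c\,\EE\int\omega e+C\int\omega .
\]
In particular, every control satisfies
\begin{equation}\label{apriori}
\EE\int\omega e\le C\Big(\cJ+\int\omega\Big).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{ims},
$|\nabla\dot\psi'|^2+\dot\psi'^2\le(1-\frac34\omega)(|\nabla\dot\psi|^2+\dot\psi^2)$. Since $U$
is even and $U''\ge-3$,
\[
U(\hat\varphi)\le(1-\omega)U(\varphi)+\omega U(0)+\tfrac32\omega\varphi^2
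\le U(\varphi)-\tfrac12\omega f(\varphi)+C\omega ,
\]
where the last step uses \eqref{f1}. The error \eqref{err2} is absorbed because
$\varkappa\to0$. Taking $s=1$ and using $\cJ'\ge0$ gives \eqref{apriori}.
\end{proof}

The second modification replaces the field near $S$ by a prescribed profile. Fix $n\ge16$.
Let $S^+$ be a closed neighborhood of $S$ contained in $\{\dist(\cdot,S)\le Cn\}$, and let
$s_0,s_1$ be sign functions. Let $\vartheta$ be a function with $|\vartheta|\le1$ and
$|\nabla\vartheta|\le C$ that equals $s_1$ outside $S^+$. We choose
\[
w=e^{-\dist(\cdot,S^+)/\sqrt n},\quad s=s_0s_1,\quad a=(1-w)s,\quad b=\vartheta-(1-w)s_1 .
\]
Then \eqref{ab} holds with a constant depending on $n$. We abbreviate
$\se:=\frac12|\nabla\psi|^2+f(\varphi)$.

\begin{lemma}\label{lem:fine}
With a constant $C$ independent of $n$, and with $o(1)\to0$ as $\eps\to0$ for fixed $n$,
\begin{multline*}
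\cJ'\le\cJ+\int_{S^+}\big(\tfrac12|\nabla\vartheta|^2+f(\vartheta)\big)-\EE\int_{S^+}\se\\
+\EE\int_{(S^+)^c}w\big(C\,\one_{\{s_0\varphi<1/2\}}-\tfrac12|\nabla\psi|^2\big)
+o(1)\Big(\cJ+\int\omega\Big).
\end{multline*}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:err} and \eqref{apriori}, the last term accounts for replacing
$U(\varphi')$ by $U(\hat\varphi)$. It also accounts for all errors bounded by
$C\omega(|\varphi-\psi|\sqrt e+\mathfrak c\,e)$.

Put $y=\dot\psi-\psi$. Then
$\int_0^1\|\dot\psi\|_{H^1}^2=\|\psi\|_{H^1}^2+\int_0^1\|y\|_{H^1}^2$ and $y'=ay$. Since
$|\nabla w|^2\le w^2/n$, \eqref{ims} gives $\|y'\|_{H^1}\le\|y\|_{H^1}$. It remains to compare
the densities
\[
\tfrac12|\nabla\psi|^2+f(\varphi)+\tfrac12(\psi^2-\varphi^2)-\tfrac32\mathfrak c\,\varphi^2
\]
for the pairs $(\psi,\varphi)$ and $(\psi',\hat\varphi)$. The last two terms change by an error
of the form just mentioned, because
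\[
(\psi'^2-\hat\varphi^2)-(\psi^2-\varphi^2)=(a^2-1)(\psi^2-\varphi^2)+2ab(\psi-\varphi).
\]
On $S^+$ we have $\psi'=\hat\varphi=\vartheta$. Outside $S^+$ we may assume locally that
$s_0=s_1=1$, since $f$ is even. There $\psi'-1=(1-w)(\psi-1)$ and
$\hat\varphi-1=(1-w)(\varphi-1)$. From \eqref{ims} and $f''\ge-1$ we get
\begin{align*}
\tfrac12|\nabla\psi'|^2&\le\tfrac12(1-w)|\nabla\psi|^2+\tfrac wn(\varphi-1)^2
+\tfrac wn(\psi-\varphi)^2,\\
f(\hat\varphi)&\le f(\varphi)-w\big(f(\varphi)-\tfrac12(\varphi-1)^2\big).
\end{align*}
Finally, $f(r)-\frac9{16}(r-1)^2$ is nonnegative for $r\ge\frac12$ and is bounded from below on
$\R$. As $n\ge16$, the claim follows.
\end{proof}

Divide the torus into $\mathsf N=\lceil L\rceil^d$ equal closed cubes, called blocks. Let $Q^*$
be the union of the blocks that touch the block $Q$. For a small $\zeta>0$, we call $Q$
\emph{good with sign} $\pm1$ if $\|\varphi\mp1\|_{L^2(Q^*)}\le\zeta$, and \emph{bad} if neither
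holds. Good blocks that touch have the same sign.

\begin{lemma}\label{lem:blocks}
Let $\kappa\in(0,\frac12]$, and let $\zeta$ be small depending on $\kappa$. If $Q$ is bad, then
\begin{equation}\label{bad}
\int_{Q^*}\big(\se+|\varphi-\psi|^2\big)\ge c_\zeta>0 .
\end{equation}
If $Q$ is good with sign $s$, then
\begin{equation}\label{good}
\big|Q\cap\{\min(s\varphi,s\psi)<1-\kappa\}\big|
\le C_\kappa\zeta^{4/d}\int_Q|\nabla\psi|^2+C_\zeta\int_Q|\varphi-\psi|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that the integral in \eqref{bad} is small. By Poincar\'e's inequality, $\varphi$ is close
to a constant in $L^2(Q^*)$. Since $f(r)\ge\frac14(|r|-1)^2$, this constant is close to $\pm1$,
and so $Q$ is good.

The bound \eqref{good} is trivial if $\|\varphi-\psi\|_{L^2(Q)}>\zeta$. Otherwise
$\|\psi-s\|_{L^2(Q)}\le2\zeta$, and the mean $\psi_Q$ is within $\kappa/4$ of $s$. The set in
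\eqref{good} is then contained in
$\{|\psi-\psi_Q|>\kappa/4\}\cup\{|\varphi-\psi|>\kappa/2\}$. Apply Chebyshev's inequality and the
Gagliardo-Nirenberg inequality
$\int_Q|g|^{2+4/d}\le C\|g\|_{L^2(Q)}^{4/d}\int_Q|\nabla g|^2$ to $g=\psi-\psi_Q$.
\end{proof}

\subsection{The upper bound}

\begin{prop}\label{prop:upper}
For every closed set $A\subset L^2(\cD)$,
\[
\limsup_{\eps\to0}T\log\nu_*(\sS u\in A)\le-c_f\inf_A\Per .
\]
\end{prop}

\begin{proof}
Let $0<I<I'<c_f\inf_A\Per$. The compact set $\mathcal K=\{c_f\Per\le I'\}$ has a positive
distance from $A$. Fix a small $\kappa$ with $(1-\kappa)^2I'>(1+\kappa)I$. We then choose, in this
order, $\zeta$ small, $n$ large, $C_1$ large and $\eps$ small. By \eqref{G} we may work on $G$.

\emph{Step 1: Contours.} Consider the blocks within $n$ steps of a bad block, where a step joins
two blocks that touch. A \emph{contour} is a connected component of their union. Diameters are
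counted in steps. Let $j_R$ be the number of contours of diameter at least $R$, and let $k_R$ be
the number of bad blocks in them. Then $k_R\ge j_RR/(2n+1)$. Let $R\ge1$ be the smallest integer
with
\begin{equation}\label{threshold}
j_R\log(\mathrm e\mathsf N/j_R)\le C_1k_R ,
\end{equation}
where the left-hand side is $0$ if $j_R=0$. Then $R\le Cn\log L$. Let $S$ be the union of the bad
blocks in contours of diameter at least $R$, and put $k=k_R$. The remaining contours are called
small.

For $R'<R$, the failure of \eqref{threshold} gives
$j_{R'}\le\mathrm e\mathsf N\exp(-C_1R'/(2n+1))$. Fill in the holes of each small contour. A
filled contour of diameter $R'$ has at most $(R'+1)^d$ blocks. So for large $C_1$, all filled
small contours together have at most $\zeta\mathsf N$ blocks. They are nested or disjoint, and
they do not meet the other contours.

The exterior boundary of a small contour consists of good blocks and is connected \cite{timar},
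so it has a single sign. On each maximal filled small contour, let $s$ be this sign. On all other
good blocks, let $s$ be the sign of the block, and put $s=1$ on $S$. Then $s$ is a sign function.
Every block outside $S$ and within $n$ steps of $S$ is good with sign $s$.

The number of possible pairs $(S,s)$ with a given $k$ is at most $\exp(C(k+1))$, where $C$
depends on $n$ and $C_1$. Indeed, by \eqref{threshold} there are at most $k\exp(C_1k)$ ways to
choose one bad block in each contour. The other blocks of $S$ are reached by trees with edges of
length at most $2n+1$. Finally, the complement of $S$ has at most $3^dk+1$ components.

On $G$, the last inequality in \eqref{f1} gives
$\int_B\varphi^2\le\zeta^{-1/2}|B|+C\zeta^{1/2}L^d$ for every set $B$. We apply this to the union
of $S$ and the filled small contours. Regarding $s$ as a function on $\cD$, we obtain
\begin{equation}\label{close}
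\|\sS u-s\|_{L^2(\cD)}\le C\zeta^{1/4}\le\tfrac12\dist(A,\mathcal K)
\qquad\text{if }k\le\zeta\mathsf N .
\end{equation}
As the constants $\pm1$ belong to $\mathcal K$, it follows that $S\ne\emptyset$ when $\sS u\in A$.

\emph{Step 2: Removing the contours.} Fix a pair $(S,s)$. Let $E$ be the event that $G$ holds,
$\sS u\in A$, and Step 1 produces this pair. Assume $\nu_*(E)>0$, and take the control of Theorem
\ref{thm:follmer}, so that $\cJ=-\tau\log\nu_*(E)$. Let $S^+$ be the union of the blocks that touch
$S$. We apply Lemma \ref{lem:fine} with $s_0=s$ and $s_1=\vartheta=1$. Here $\int\omega\le Ck$.

The weight $w$ varies by a bounded factor on each block. So on the blocks within $n$ steps of $S$,
\eqref{good} and the smallness of $\zeta$ show that the indicator in Lemma \ref{lem:fine} is
dominated by the gradient term, up to an error covered by \eqref{err1}. The integral of $w$ over
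all other blocks is at most $\delta_nk$, where $\delta_n\to0$ as $n\to\infty$. Since $\cJ'\ge0$,
\[
\cJ\ge\EE\int_{S^+}\se-C\delta_nk-o(1)(\cJ+k).
\]
By \eqref{bad}, \eqref{err1} and \eqref{apriori} we also have
$\EE\int_{S^+}\se\ge3^{-d}c_\zeta k-o(1)(\cJ+k)$. For large $n$ and small $\eps$, these two bounds
give, with $c_1=c_1(\zeta)>0$,
\begin{equation}\label{cost}
\cJ\ge c_1k,\qquad \cJ\ge(1-\kappa)\,\EE\int_{S^+}\se .
\end{equation}

\emph{Step 3: The sharp constant.} Assume that $k\le IL^{d-1}/c_1$. Put
$\Phi(r)=\int_0^r\sqrt{2f}\,\one_{[\kappa-1,1-\kappa]}$, so that $2\Phi(1)\ge(1-\kappa)c_f$. Let $w_1$
take values in $[0,1]$, equal $1$ on $S$ and $0$ outside $S^+$, and satisfy $|\nabla w_1|\le C$.
Consider
\[
g=\Phi(s)+w_1\big(\Phi(\psi)-\Phi(s)\big)\in W^{1,1}.
\]
We have $|\nabla\Phi(\psi)|\le\se+C|\varphi-\psi||\nabla\psi|$. Also, $\Phi(\psi)=\Phi(s)$ unless
$s\psi<1-\kappa$. Using \eqref{good} on $S^+\setminus S$, we get for small $\zeta$
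\begin{equation}\label{mm}
\EE\int|\nabla g|\le(1+\kappa)\,\EE\int_{S^+}\se+o(1)(\cJ+k).
\end{equation}
On the other hand, for small $\eps$,
\begin{equation}\label{mm2}
\int|\nabla g|\ge(1-\kappa)I'L^{d-1}\qquad\text{almost surely.}
\end{equation}
If not, rescale a sequence of counterexamples to $\cD$. It is bounded in $BV$, and $g=\Phi(1)s$
outside a set of measure $O(\eps)$. A subsequence of the functions $s$ then converges in $L^2$. By
lower semicontinuity its limit lies in $\mathcal K$, which contradicts \eqref{close}. Combining
\eqref{cost}, \eqref{mm} and \eqref{mm2}, we find $\cJ\ge IL^{d-1}$.

\emph{Step 4: Summation.} For every $k$ we have shown that $\cJ\ge\max\{c_1k,IL^{d-1}\}$. Since
$\tau\to0$,
\[
\nu_*(\{\sS u\in A\}\cap G)\le\sum_{k\ge1}
\exp\Big(C(k+1)-\frac1\tau\max\{c_1k,IL^{d-1}\}\Big)\le e^{-(I-o(1))/T}.\qedhere
\]
\end{proof}

\subsection{The lower bound}

Put $\delta_\eps=\varkappa^{1/4}$. Since $\delta_\eps\ge\tau^{1/4}$, we have
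$T\log(L/\delta_\eps)\to0$.

\begin{prop}\label{prop:lower}
Let $g$ be $\{\pm1\}$-valued with a smooth interface and with mean $m$. For every neighborhood $O$ of
$g$ in $L^2(\cD)$,
\[
\liminf_{\eps\to0}T\log\nu_*\big(\sS u\in O,\ |\bar\phi-m|\le\delta_\eps/L\big)\ge-c_f\Per(g).
\]
\end{prop}

\begin{proof}
\emph{Step 1: Creating the interface.} By Proposition \ref{prop:upper} and the symmetry $u\to-u$,
the event $\{\|\sS u-1\|_{L^2(\cD)}\le\eta\}$ has probability tending to $\frac12$ for each small
$\eta$. Take the control of Theorem \ref{thm:follmer} for this event. Then $\cJ\le\tau\log3$, and
translation invariance gives $\EE(\varphi(x)-1)^2\le\eta^2$ for every $x$.

Let $S$ be the interface of $g$ in microscopic variables, and let $S^+$ be its $n$-neighborhood. Take
$s_0=1$ and $s_1=g$. Let $\vartheta$ be the profile $\tanh(z/\sqrt2)$ in the signed distance $z$ to $S$,
cut off so that it equals $\pm1$ outside $S^+$. Since $\one_{\{\varphi<1/2\}}\le4(\varphi-1)^2$, Lemma
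\ref{lem:fine} gives
\[
\cJ'\le\big(c_f\Per(g)+\delta_n+C_n\eta^2+o(1)\big)L^{d-1},
\qquad \delta_n\to0\ \text{ as }n\to\infty .
\]
We have $\hat\varphi=\vartheta+a(\varphi-1)$. So by \eqref{err1}, the new field satisfies
$\|\sS u'-g\|_{L^2(\cD)}\le2\eta$ with probability tending to one. Apply Theorem \ref{thm:follmer} and
\eqref{entropy}. Letting $\eta\to0$ and then $n\to\infty$, and using that the events below increase with
$\eta$, we obtain for every $\eta>0$
\begin{equation}\label{low1}
\liminf_{\eps\to0}T\log\nu_*(E)\ge-c_f\Per(g),\qquad E:=\{\|\sS u-g\|_{L^2(\cD)}\le\eta\}.
\end{equation}

\emph{Step 2: Adjusting the mass.} Choose points $x_\pm$ in the two phases of $g$, and a small radius
$\rho_0$. For $|r|\le\rho_0L$, let $B_r$ be the ball of microscopic radius $|r|$ around $x_+$ if $r\ge0$,
and around $x_-$ if $r<0$. Let $S_r=\partial B_r\cup\{x_+,x_-\}$, and let $s_r$ equal $-1$ on $B_r$ and
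$1$ elsewhere. Put $a_r=(1-\omega_r)s_r$, where $\omega_r$ is the weight of $S_r$.

On $E$, the function $r\mapsto\overline{a_r\varphi}$ is Lipschitz with a uniform constant. If $\eta$ is
small compared with $\rho_0^d$, it is larger than $m$ at $r=-\rho_0L$ and smaller than $m$ at $r=\rho_0L$.
Therefore $E$ is covered by at most $CL^2/\delta_\eps$ of the events
\[
E_r:=E\cap\big\{|\overline{a_r\varphi}-m|\le\delta_\eps/(2L)\big\}.
\]
Hence there is a deterministic $r=r_\eps$ for which $E_r$ also satisfies \eqref{low1}. Take the control
for $E_r$ and modify it as in Lemma \ref{lem:crude}. Then
\[
\cJ'\le\big(c_f\Per(g)+C\rho_0^{d-1}+o(1)\big)L^{d-1}.
\]
By \eqref{err1} and \eqref{apriori},
\[
\EE\big|\bar\phi'-\overline{a_r\varphi}\big|\le C\varkappa^{1/2}L^{-d}\,\EE\int\omega_re
\le C\varkappa^{1/2}/L=o(\delta_\eps/L).
\]
So with probability tending to one we have $|\bar\phi'-m|\le\delta_\eps/L$ and
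$\|\sS u'-g\|_{L^2(\cD)}\le2\eta+C\rho_0^{d/2}$. We conclude by Theorem \ref{thm:follmer} and
\eqref{entropy}, letting $\rho_0\to0$.
\end{proof}

\subsection{The mass constraint}\label{sec:mass}

We prove Theorem \ref{thm:ldp} in case (A). Under $\mu$, the mean $\bar\phi$ is an independent Gaussian with
variance $\tau L^{-d}$. By \eqref{f2}, adding a constant of size at most $\delta_\eps/L$ to a field in $G$
changes $V(\phi)+\frac12L^d\bar\phi^2$ by $o(L^{d-1})$.

Let $z_\eps$ be $2\delta_\eps/L$ times the density of $\bar\phi$ at $m$ under $\nu_*$. For every measurable
set $E\subset G$ of fields with mean $m$, it follows that
\[
\nu_*\big(\{\phi+c:\ \phi\in E,\ |c|\le\delta_\eps/L\}\big)=e^{o(1/T)}z_\eps\,\nu(E),
\]
uniformly in $E$. We combine this with \eqref{G}, used for $C_0$ and $C_0/2$, and with Propositions
\ref{prop:upper} and \ref{prop:lower}. For $A$ closed and $O$ open in $\{g:\int g=m\}$, we get
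\begin{align*}
\limsup T\log\big(z_\eps\nu(\{\sS u\in A\}\cap G)\big)&\le-c_f\inf_A\Per,\\
\liminf T\log\big(z_\eps\nu(\sS u\in O)\big)&\ge-c_f\inf_O\Per .
\end{align*}
For the first bound, apply Proposition \ref{prop:upper} to small closed neighborhoods of $A$ and use that
$\Per$ has compact sublevel sets. For the second, use that a set of finite perimeter can be approximated, in
$L^1$ and in perimeter, by smooth sets of the same volume \cite{modica}. Taking for $A$ and $O$ the whole
space shows that $T\log z_\eps\to-c_f\min\Per$. This proves the large deviation principle for $\sS u$.

It remains to replace $\sS$ by $\sP$. The multiplier $\sP-\sS$ is supported on $c\Lambda\le|k|\le\Lambda$. So
under $\mu_m$, the norm $\|(\sP-\sS)u\|_{L^2(\cD)}$ has mean $O(\varkappa^{1/2})$. By Gaussian concentration it
exceeds $\eta$ with probability at most $\exp(-c\eta^2\Lambda^2L^d/\tau)$. Since
$d\nu/d\mu_m\le\exp(CL^d/\tau)$ and $\Lambda\to\infty$, the variables $\sS u$ and $\sP u$ are exponentially
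equivalent. \qed

\subsection{The renormalized measure}

For $x\in\cD$, let $\cT_x$ be the map that translates $\sP u$ by $x$ and leaves $(1-\sP)u$ unchanged. It
preserves $\mu_m$ and $V$, and hence the measure \eqref{gibbs}.

In case (B), let $\nu_\Lambda$ be the measure \eqref{gibbs} with $\Lambda=T^{-100}$. This choice satisfies (A),
because $\tau\log(1/T)\to0$. Put $\rho=d\nu/d\nu_\Lambda$.

\begin{lemma}\label{lem:uv}
In case (B) there is a set $\cG$, invariant under all $\cT_x$, such that $\rho=1+O(T)$ on $\cG$ and
$\nu(\cG^c)+\nu_\Lambda(\cG^c)\le e^{-T^{-3}}$.
\end{lemma}

\begin{proof}
Let $V_{\Lambda'}=\int\big(\frac14:\!\varphi^4\!:-:\!\varphi^2\!:\big)$ be the Wick ordered interaction with
frequency cutoff $\Lambda'$, and let $V_\infty$ be its limit. Then $\nu\propto e^{-V_\infty/\tau}\mu_m$. The
standard estimates \cite[Chapter V]{simon} are
\[
V_{\Lambda'}\ge-CL^2\log^2\Lambda',\qquad
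\|V_\infty-V_{\Lambda'}\|_{L^2(\mu_m)}\le CL\Lambda'^{-1/2}.
\]
By hypercontractivity, the second one implies
\begin{equation}\label{hyper}
\mu_m\big(|V_\infty-V_{\Lambda'}|>r\big)\le C\exp\big(-c\,(r\Lambda'^{1/2}/L)^{1/2}\big).
\end{equation}
Note that $L\le1/T$ and $L^2/\tau\le T^{-2}$. Using \eqref{hyper} with $r=1$ for all dyadic
$\Lambda'\ge T^{-100}$, we get $\int e^{-2V_\infty/\tau}d\mu_m\le\exp(T^{-3})$. By Jensen's inequality,
$\int e^{-V_\infty/\tau}d\mu_m\ge\exp(-CT^{-2})$. Thus a set of $\mu_m$-measure at most $\exp(-T^{-5})$ has
measure at most $\exp(-T^{-4})$ under $\nu$. The same holds for $\nu_\Lambda$, whose density is at most
$\exp(CT^{-2})$.

Define
\[
\cG:=\Big\{\sup|\varphi|\le\Lambda^{1/4},\quad
\sup_{x\in\cD}\big|(V_\infty-V_\Lambda)(\cT_xu)\big|\le\tau T\Big\}.
\]
The function of $x$ in this definition is a trigonometric polynomial with frequencies at most $4K$. By
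Bernstein's inequality, its supremum is at most twice its maximum over a grid of $CK^2$ points. The same is true
for $\sS u$. Now \eqref{hyper} with $r=\tau T/2$, the Gaussian tail bound and a union bound give
$\mu_m(\cG^c)\le\exp(-T^{-5})$.

On $\cG$ the amplitude cutoff is inactive, so $\rho$ is a constant multiple of
$\exp(-(V_\infty-V_\Lambda)/\tau)$. The constant is $1+O(T)$, since $\cG$ has almost full mass under both measures.
\end{proof}

Lemma \ref{lem:uv} transfers the large deviation principle from $\nu_\Lambda$ to $\nu$. This completes the proof of
Theorem \ref{thm:ldp}. In case (A) we set $\rho=1$ and let $\cG$ be the whole space.

\subsection{Time reversal}

We return to macroscopic variables and measure time in units of $1/T$. The Dirichlet form is now
$\int\|\nabla F\|_\HH^2\,d\nu$, and the noise is $\sqrt2\,dB$ with $B_t=\sqrt T\,\cW(t/T)$. The process $B$ is a
functional of the path $u$. Let $\PP_\nu$ be the law of the stationary solution.

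Fix a time interval $[0,\lambda]$. For a vector field $\bb\in L^2(\nu;\HH)$ we define
\[
M^{\bb}_t:=\sqrt2\int_0^t\langle\bb(u_s),dB_s\rangle,\qquad
A^{\bb}_t:=M^{\bb}_t+\hat M^{\bb}_\lambda-\hat M^{\bb}_{\lambda-t}.
\]
Here $\hat M^{\bb}$ is the functional $M^{\bb}$ evaluated on the reversed path $u_{\lambda-\cdot}$. At time $\lambda$,
both martingales have the bracket $2\int_0^\lambda\|\bb(u_s)\|_\HH^2\,ds$.

Let $\ba$ be a cylinder field, that is, a finite combination of Fourier modes whose coefficients are cylinder
functions. Let $\dv_\nu\ba\in L^2(\nu)$ be defined by $\int F\dv_\nu\ba\,d\nu=-\int\langle\nabla F,\ba\rangle\,d\nu$. By
It\^o's formula,
\[
\int_0^t\langle\ba,\circ\,du\rangle=M^{\ba}_t+\int_0^t\dv_\nu\ba(u_s)\,ds .
\]
The Stratonovich integral changes sign under time reversal, and $\PP_\nu$ is reversible. This gives the decomposition
of \cite{lz}:
\begin{equation}\label{LZ}
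A^{\ba}_t=-2\int_0^t\dv_\nu\ba(u_s)\,ds,\qquad
\int_0^t\langle\ba,\circ\,du\rangle=M^{\ba}_t-\tfrac12A^{\ba}_t .
\end{equation}

\begin{lemma}\label{lem:free}
The fields $\bb_i(u):=-\gamma^{-1}\rho^{-1}\one_\cG\,\partial_i\sP u$ satisfy $A^{\bb_i}=0$ almost surely.
\end{lemma}

\begin{proof}
The measure $\rho^{-1}\one_\cG\,\nu$ is invariant under $\cT_x$. Differentiating in $x_i$, we see that
$\int\langle\nabla F,\bb_i\rangle\,d\nu=0$ for every cylinder function $F$. Choose cylinder fields $\ba_l\to\bb_i$ in
$L^2(\nu;\HH)$. Then
\[
\Big|\int F\dv_\nu\ba_l\,d\nu\Big|\le\|\ba_l-\bb_i\|_{L^2(\nu;\HH)}\|\nabla F\|_{L^2(\nu;\HH)} ,
\]
and this bound extends to the domain of the form. By the spectral theorem, as in \cite{kv},
\[
\EE_\nu\Big(\int_0^t\dv_\nu\ba_l(u_s)\,ds\Big)^2\le2t\,\|\ba_l-\bb_i\|^2_{L^2(\nu;\HH)}\longrightarrow0 .
\]
Thus $A^{\ba_l}_t\to0$ by \eqref{LZ}, while $A^{\ba_l}_t\to A^{\bb_i}_t$ by the It\^o isometry.
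\end{proof}

We shall use that, for a continuous local martingale $M$ with $M_0=0$,
\begin{equation}\label{expmart}
\PP\big(\sup|M|\ge r,\ [M]\le q\big)\le2e^{-r^2/(2q)} .
\end{equation}

\subsection{Stability of the droplet}

Let $\PP$ be the law of the solution started from $\nu_0$. Put $\Theta=\lambda N$. For $0<\eta\le\eta_0$, consider the
event
\[
\Omega_\eta:=\Big\{\sup_{t\le\Theta}\sd(u_t)\le\eta,\quad\int_0^\Theta\one_{\cG^c}(u_t)\,dt\le T\Big\}.
\]
Let $h(t)$ be the entropy of the law of $u_t$ relative to $\nu$. It is nonincreasing in $t$.

\begin{lemma}\label{lem:stable}
For small $\eps$ we have $\PP(\Omega_\eta^c)\le C_\eta T(1+\cH_0)$ and $h(0)-h(\Theta)\le C(1+\cH_0)$.
\end{lemma}

\begin{proof}
The rate function in Theorem \ref{thm:ldp} attains its infimum on closed sets. By the choice of $\eta_0$, we therefore
have
\begin{equation}\label{shell}
\nu(\cN)\ge e^{-C/T},\qquad\nu(\eta/2\le\sd\le\eta_0)\le e^{-2c_\eta/T}\nu(\cN).
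\end{equation}
The function $\sd$ depends on finitely many modes and is $K$-Lipschitz on $\HH$. Apply \eqref{LZ} to the gradients of
smooth approximations of $\sd$, on a time interval of length $T^2K^{-2}$. By \eqref{expmart}, the oscillation of
$\sd(u_t)$ on such an interval exceeds $\eta/2$ with $\PP_\nu$-probability at most $C\exp(-c\eta^2T^{-2})$.

Cover $[0,\Theta]$ by such intervals. Their number is $e^{o(1/T)}$. Suppose that a path starts in $\cN$, has no such
oscillation, and leaves $\{\sd\le\eta\}$. Then $\eta/2\le\sd\le\eta_0$ at one of the grid times. The second condition in
$\Omega_\eta$ is handled by Lemma \ref{lem:uv} and Markov's inequality. With \eqref{shell} we conclude that
$\Omega_\eta^c$ has probability at most $e^{-c_\eta/T}$ for the solution started from $\nu^\circ$. The entropy of $\PP$
relative to the law of that solution is $\cH_0$. So \eqref{entropy} gives the first claim.

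Next, $h(0)=\cH_0+\log(1/\nu(\cN))$. By \eqref{entropy},
\[
h(\Theta)\ge\PP(\Omega_{\eta_0})\log(1/\nu(\cN))-\log2 .
\]
The second claim now follows from the first one and \eqref{shell}.
\end{proof}

If $\|\sP u-\chi_x\|_{L^2}\le\eta$ with $\eta$ small, then $|X(u)-x|\le C\eta$, and hence
\begin{equation}\label{tube}
\|\sP u-\chi_{X(u)}\|_{L^2}\le C\eta^{1/2}.
\end{equation}
Together with Lemma \ref{lem:stable}, this proves part (i) of Theorem \ref{thm:main}.

\subsection{Final step}

By Lemma \ref{lem:stable}, the decrement $h(j\lambda)-h((j+1)\lambda)$ is bounded for all $j<N$ if $\cH_0$ is bounded. In
general it exceeds $1$ for at most $C(1+\cH_0)$ indices. So (ii) and (iii) follow once we prove \eqref{conv} for intervals
on which this decrement is at most a constant $C_2$. We shift time so that the interval is $[0,\lambda]$.

\emph{Step 1: A better center.} Fix a small $\delta>0$. Let $\sP_J$ be the projection onto the modes $|k|\le J$, with
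$J\ge2\pi$ independent of $\eps$. The map $x\mapsto\sP_J\chi_x$ embeds $\cD$ smoothly into a finite dimensional space. For
$\sP_Ju$ near its image, let $X^J(u)$ be the point $x$ that minimizes $\|\sP_J(u-\chi_x)\|_\HH$. This is a smooth function
of $\sP_Ju$, and
\[
\nabla X^J_i(\chi_x)=-\gamma_J^{-1}\sP_J\partial_i\chi_x,\qquad\gamma_J:=\|\sP_J\partial_i\chi\|_\HH^2 .
\]
As $J\to\infty$, the right-hand side converges in $\HH$ to $-\gamma^{-1}\partial_i\chi_x$, uniformly in $x$.

We choose $J$ large and then $\eta$ small. In view of \eqref{tube}, we can arrange that on $\{\sd\le\eta\}$
\begin{equation}\label{center}
|X^J-X|+\|\nabla X^J_i+\gamma^{-1}\partial_i\chi_X\|_\HH+\|\sP u-\chi_X\|_{L^2}\le\delta .
\end{equation}
Let $\ba_i$ be a cylinder field that equals $\nabla X^J_i$ on this set. Since $\|\partial_ig\|_\HH\le\|g\|_{L^2}$, the field
$\bb_i$ of Lemma \ref{lem:free} satisfies
\[
\|\ba_i-\bb_i\|_\HH\le C(\delta+T)+C\one_{\cG^c}\qquad\text{on }\{\sd\le\eta\}.
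\]
Hence, on $\Omega_\eta$ and for small $\eps$,
\begin{equation}\label{bracket}
\int_0^\lambda\|\ba_i-\bb_i\|_\HH^2\,dt\le C\delta^2\lambda .
\end{equation}

\emph{Step 2: The drift.} The identities \eqref{LZ} and Lemma \ref{lem:free} hold $\PP_\nu$-almost surely, and therefore also
$\PP$-almost surely. On $\Omega_\eta$ they give
\[
X^J_i(u_t)-X^J_i(u_0)=M^{\ba_i}_t-\tfrac12A^{\ba_i}_t=M^{\ba_i}_t-\tfrac12A^{\ba_i-\bb_i}_t .
\]
In the present units, the Brownian term in \eqref{conv} is
$-\sqrt2\,\gamma^{-1}\int_0^t\langle\partial_i\chi_X,dB\rangle$. By \eqref{center}, it differs from $M^{\ba_i}$ by a
$\PP$-martingale whose bracket is at most $2\delta^2\lambda$ on $\Omega_\eta$. By \eqref{expmart} and \eqref{bracket}, the
probability that $\Omega_\eta$ occurs and that this martingale or $M^{\ba_i-\bb_i}$ exceeds $\sqrt{\delta\lambda}$ in absolute
value is at most $4e^{-c/\delta}$.

It remains to bound $\hat M^{\ba_i-\bb_i}$. Let $p_t$ be the density of the law of $u_t$ with respect to $\nu$. On
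$[0,\lambda]$ we have $\PP=p_0(u_0)\PP_\nu$. Define $\mathbb Q:=p_\lambda(u_\lambda)\PP_\nu$. Then
\[
\cH(\PP|\mathbb Q)=\EE\log p_0(u_0)-\EE\log p_\lambda(u_\lambda)=h(0)-h(\lambda)\le C_2 .
\]
Under $\mathbb Q$, the reversed path is the solution with initial law $p_\lambda\nu$. So $\hat M^{\ba_i-\bb_i}$ is a local
martingale under $\mathbb Q$. The event that \eqref{bracket} holds and $\sup|\hat M^{\ba_i-\bb_i}|\ge\sqrt{\delta\lambda}$ has
$\mathbb Q$-probability at most $2e^{-c/\delta}$. By \eqref{entropy}, its $\PP$-probability is at most $C(1+C_2)\delta$.

Altogether, the left-hand side of \eqref{conv} is at most $C\sqrt\delta$, except on an event of probability at most
\[
\PP(\Omega_\eta^c)+Ce^{-c/\delta}+C(1+C_2)\delta .
\]
Letting $\eps\to0$ and then $\delta\to0$ completes the proof of Theorem \ref{thm:main}. \qed

\begin{proof}[Proof of Corollary \ref{cor:einstein}]
In the present time units, the additional drift is $\Delta\Psi\,dt$. By Girsanov's theorem, the law of the forced solution on
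$[0,1]$ has a density with respect to $\PP$ whose second moment is $\exp(\frac12\|\Delta\Psi\|_\HH^2)$. Therefore \eqref{conv},
with $\lambda=1$ and $j=0$, also holds under the new law. Under that law, $B_t-t\Delta\Psi/\sqrt2$ is a cylindrical Wiener
process. Since $\langle\partial_i\chi_x,\Delta\Psi\rangle=\partial_i\mathcal U(x)$, we obtain
\[
X(t/T)=X(0)-\gamma^{-1}\int_0^t\nabla\mathcal U(X(s/T))\,ds+\sqrt{2/\gamma}\,\tilde\beta(t)+o(1),
\]
uniformly in $t\le1$ and in probability. As $\nabla\mathcal U$ is Lipschitz, Gronwall's lemma gives the claim.
\end{proof}

\end{document}
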